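\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{There are infinitely many polynomial bijections $\N^m \to \N$ when $m$ is large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for each sufficiently large $m$, there are polynomial
bijections $\N^m \to \N$ of arbitrarily large degree, and that no algorithm
recognizes such bijections.
Thus the classification predicted by Fueter and P\'olya for $m=2$ has no
analogue in high dimension.
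We also obtain polynomial bijections $\N^m \to \Z$.
These results come from a construction that converts any nonconstant
polynomial parametrization of a set into a one-to-one polynomial
parametrization of the same set.
\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

We write $\N=\{0,1,2,\ldots\}$.
For $x \in \N^m$, let $\|x\|$ be the largest coordinate of $x$.
\defi{Listable} means recursively enumerable.

\subsection{Packing polynomials}

A \defi{packing polynomial} in dimension $m$ is a polynomial that maps $\N^m$
bijectively onto $\N$.
The basic example is Cantor's polynomial $(x+y)(x+y+1)/2+y$.
Fueter and P\'olya \cite{FP23} showed that, up to exchanging $x$ and $y$,
it is the only quadratic packing polynomial in dimension~$2$,
and they conjectured that none of higher degree exists.
Lew and Rosenberg \cite{LR78} excluded degrees $3$ and $4$.

In higher dimension, call a packing polynomial $f$ \defi{diagonal} if
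$f(x)<f(x')$ whenever $\sum x_i<\sum x_i'$.
Chowla \cite{Cho61} gave one in each dimension,
and Morales and Lew \cite{ML96} found more.
Other packing polynomials arise by substituting packing polynomials in
disjoint sets of variables into one another \cite{Lew79}.
Starting from diagonal polynomials, this yields only finitely many examples
in dimension $m$, all of degree at most $2^{m-1}$.
The Fueter--P\'olya problem in dimension $m$ is to determine all
packing polynomials; see \cite[Chapter~I]{Smo91} and \cite{Nat16} for accounts
of the subject.
To our knowledge, no examples beyond those just described have been found,
and it has been open whether their number is finite in each dimension.

\subsection{Main results}

In high dimension, the list is infinite and cannot be described effectively.

\begin{theorem}
\label{T:main}
There is an integer $m_0$ such that the following hold for every $m \ge m_0$.
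\begin{enumerate}
\item[(a)] The ring $\Z[x_1,\ldots,x_m]$ contains packing polynomials of
arbitrarily large degree.
\item[(b)] Let $S \subseteq \Z$ be a set containing all sufficiently large
positive integers. Then some $f \in \Z[x_1,\ldots,x_m]$ maps $\N^m$ bijectively
onto $S$ if and only if $S$ is listable.
In particular, there is a polynomial bijection $\N^m \to \Z$.
\item[(c)] No algorithm decides whether a given $f \in \Z[x_1,\ldots,x_m]$
is a packing polynomial.
\end{enumerate}
\end{theorem}

The same construction removes the repetitions from an arbitrary
polynomial parametrization.

\begin{theorem}
\label{T:parametrization}
There is an integer $k$ with the following property.
Let $g \colon \N^r \to \Q^s$ be a nonconstant polynomial map with rational
coefficients, and let $m \ge r+k$.
Then there is a polynomial map $\varphi \colon \N^m \to \N^r$ with integer
coefficients such that $g \circ \varphi$ is a bijection from $\N^m$
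onto $g(\N^r)$.
\end{theorem}

\begin{corollary}
Each of the following sets is the bijective image of some $\N^m$ under a
polynomial map with integer coefficients:
the lattice $\Z^s$ for $s \ge 1$, the group $\SL_2(\Z)$,
the set of composite numbers, and the set of positive non-squares.
\end{corollary}

\begin{proof}
By Theorem~\ref{T:parametrization}, it is enough to exhibit each set as the
image of some $\N^r$ under a polynomial map with integer coefficients.
An image of $\Z^r$ is an image of $\N^{2r}$.
This handles $\Z^s$, and also $\SL_2(\Z)$, which is a polynomial image of
$\Z^{46}$ by \cite{Vas10}.
The composite numbers are the values of $(a+2)(b+2)$.
For the last set, put
\[
   M=(t+1)\left( (t-n^2-1-a)^2+(a+b+1-2n)^2 \right),
   \qquad g=t+M^2+M .
\]
Given $t \in \N$, there exist $n,a,b \in \N$ with $M=0$ exactly when $t$ is
a non-square, and then $g=t$.
If $M \ne 0$, then $M>t$, so $M^2<g<(M+1)^2$.
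\end{proof}

\begin{remark}
The $m_0$ given by our proof is large, and we have not computed it.
The proof says nothing about the original case $m=2$.
Nor does it produce a bijection $\Z^m \to \Z$:
replacing each variable by a sum of four squares destroys injectivity.
\end{remark}

\subsection{Single-fold representations}

A set $A \subseteq \N^n$ is \defi{single-fold} if there are $l \ge 0$ and
$\Phi \in \Z[a_1,\ldots,a_n,y_1,\ldots,y_l]$ such that $\Phi(a,y)=0$ has
exactly one solution $y \in \N^l$ for $a \in A$, and no solution
for $a \in \N^n - A$.
A function is \defi{single-fold} if its graph is.

Our bijections behave in two ways.
Away from a certain hypersurface, they take large and widely spaced values.
On the hypersurface, they take each of the remaining values once.
So the hypersurface must give a single-fold representation of the complement
of a set that depends on the hypersurface itself.
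Kleene's recursion theorem resolves this circularity, once we know the following.

\begin{theorem}
\label{T:single-fold}
Every listable subset of $\N^n$ is single-fold.
\end{theorem}

\begin{remark}
Matiyasevich \cite{Mat74} proved Theorem~\ref{T:single-fold} with
exponentiation allowed in the equation, and raised the question of
eliminating it; see also \cite{Mat10}.
We prove Theorem~\ref{T:single-fold} in full because we need it,
but we claim no priority for it.
The results that we put forward as new are
Theorems~\ref{T:main} and~\ref{T:parametrization}.
The idea of building a polynomial that equals a parameter on the zero set of
an equation, and takes harmless values elsewhere, is Putnam's \cite{Put60}.
His polynomials are far from injective.
\end{remark}

\subsection{A function of intermediate growth}

To eliminate exponentiation, we need one single-fold function that grows faster
than polynomials but much more slowly than $2^a$.

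\begin{theorem}
\label{T:growth}
There exist a single-fold function $F \colon \Z_{\ge 1} \to \Z_{\ge 1}$
and a real number $\delta>0$ such that
$\log F(a) \sim \delta (\log a)^4$ as $a \to \infty$.
\end{theorem}

The function is built from heights on an elliptic curve of rank~$1$.
The quadratic growth of these heights has been used in diophantine definitions
before, for instance in \cite{Poo02} and \cite{CZ07}.

\subsection{Outline of paper}

Section~\ref{S:growth} records the closure properties of single-fold sets
and proves Theorem~\ref{T:growth}.
In Section~\ref{S:exponentiation}, the function $F$ is used to single out one
solution of a Pell equation, which leads to Theorem~\ref{T:single-fold}.
Section~\ref{S:bijections} constructs the bijections
and proves Theorems~\ref{T:main} and~\ref{T:parametrization}.

\section{Single-fold functions from heights}
\label{S:growth}

\begin{lemma}
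\label{L:closure}
\hfill
\begin{enumerate}
\item[(a)] Finite intersections and finite disjoint unions of single-fold
sets are single-fold.
\item[(b)] If $A \subseteq \N^{n+l}$ is single-fold and the projection
$A \to \N^n$ is injective, then its image is single-fold.
\item[(c)] Any subset of $\N^n$ defined by a boolean combination of polynomial
equations and inequalities with integer coefficients is single-fold.
\item[(d)] For $p,q \in \Z[a_1,\ldots,a_n]$, the conditions
``$q>0$ and $q \mid p$'' and ``$q>0$ and $\gcd(p,q)=1$''
define single-fold sets.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Phi(a,y)$ and $\Psi(a,z)$ represent the two sets, with $y$ and $z$
disjoint lists of variables.
For the intersection, use $\Phi^2+\Psi^2$.
For a disjoint union, use
$\left(\Phi^2+\sum z_i^2\right)\left(\Psi^2+\sum y_i^2\right)$.

(b) Regard the last $l$ coordinates as additional unknowns.

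(c) The condition $p>0$ is represented by $p-1-y$.
A boolean combination is a disjoint union of sets on which each of the
polynomials involved has a prescribed sign, so (a) applies.

(d) Suppose $q>0$.
Then $q \mid p$ if and only if $p^2=(qy)^2$ for some $y \in \N$.
Also $\gcd(p,q)=1$ if and only if $q \mid py-1$ for some $y \in \N$ with $y<q$.
In both cases $y$ is unique.
\end{proof}

By (a) and (b), a condition remains single-fold when single-fold functions are
substituted for its variables.
In particular, single-fold functions are closed under composition.

Let $E$ be the elliptic curve $y^2+y=x^3-x$.
The group $E(\Q)$ is infinite cyclic \cite[Table~1, curve 37A1]{Cre97};
let $P$ be a generator.
Encode a rational number by the unique $(a,b,d) \in \N^3$ such that the number
equals $(a-b)/d$, with $ab=0$, $d \ge 1$, and $\gcd(a+b,d)=1$.
Encode a nonzero point of $E(\Q)$ by the codes of its two coordinates,
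and encode the identity $O$ by $0 \in \N^6$.
Each point has exactly one code, and by Lemma~\ref{L:closure} the set of codes is
single-fold.
The group law is given by rational functions on finitely many pieces
cut out by equations and inequations, so addition and subtraction
on $E(\Q)$ are single-fold.
So is the naive height $H$, defined by $H(O)=1$ and by $H(Q)=\max(a+b,d)$ if
the $x$-coordinate of $Q$ has code $(a,b,d)$.

By the theory of the canonical height \cite[Theorem~VIII.9.3]{Sil09},
there are $\gamma_0,\kappa>0$ such that
$|\log H(nP)-\gamma_0 n^2| \le \kappa$ for all $n \in \Z$.
Fix an integer $C$ with $\log C \ge 3\kappa$, and then an integer $\nu \ge 1$
such that $\gamma:=\gamma_0\nu^2$ exceeds $\log C+3\kappa$.
Put $R=\nu P$ and $h_n=H(nR)$. Then
\begin{equation}
\label{E:height}
     |\log h_n-\gamma n^2| \le \kappa \qquad \text{for all } n \in \Z .
\end{equation}
We have $h_{-n}=h_n$, and $1=h_0<h_1<h_2<\cdots$ because $\gamma>2\kappa$.
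The subgroup $\Z R=\nu E(\Q)$ is single-fold, since multiplication by $\nu$ is
single-fold and injective.

\begin{lemma}
\label{L:square}
For $j,n \in \Z$, we have $j=n^2$ if and only if
\[
     h_{j+1} \le C\, h_{j-1} h_{2n}
     \quad\text{and}\quad
     h_{j-1} h_{2n} \le C\, h_{j+1} .
\]
\end{lemma}

\begin{proof}
By \eqref{E:height},
\[
   \log h_{j+1}-\log h_{j-1}-\log h_{2n} = 4\gamma(j-n^2)+\theta
\]
with $|\theta| \le 3\kappa$.
If $j=n^2$, the right side has absolute value at most $3\kappa \le \log C$.
If $j \ne n^2$, its absolute value is at least $4\gamma-3\kappa>\log C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:growth}]
For each integer $a \ge 1$ there is exactly one $n \in \Z$ with
$h_{n-1} \le a<h_n$.
Indeed, $h_{n-1}<h_n$ forces $n \ge 1$, and the sequence $(h_n)_{n \ge 0}$
increases strictly from $1$.
Define $F_0(a)=h_{n^2}$ for this $n$.
By Lemma~\ref{L:square}, $v=F_0(a)$ if and only if there are
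$Q,Q' \in \Z R$ such that
\begin{gather*}
   H(Q-R) \le a<H(Q), \qquad v=H(Q'), \\
   H(Q'+R) \le C\,H(Q'-R)H(2Q), \qquad H(Q'-R)H(2Q) \le C\,H(Q'+R).
\end{gather*}
The only possible choice is $Q=nR$ and $Q'=n^2R$, so $F_0$ is single-fold.

As $a \to \infty$, \eqref{E:height} gives $\log a \sim \gamma n^2$ and
$\log F_0(a) \sim \gamma n^4$.
Hence $\log F_0(a) \sim \gamma^{-1}(\log a)^2$.
Take $F=F_0 \circ F_0$ and $\delta=\gamma^{-3}$.
\end{proof}

\section{Exponentiation}
\label{S:exponentiation}

For $a \ge 2$ and $n \in \N$, define $X_n(a),Y_n(a) \in \N$ by
\[
   X_n(a)+Y_n(a)\sqrt{a^2-1}=\left(a+\sqrt{a^2-1}\right)^n .
\]
These pairs are all the solutions in $\N^2$ of $X^2-(a^2-1)Y^2=1$;
see \cite[\S2]{Dav73}.
Both sequences satisfy $w_{n+1}=2aw_n-w_{n-1}$, so induction on $n$ gives
\begin{gather}
   2^{n-1} \le Y_n(a) \le (2a)^{n-1} \quad \text{for } n \ge 1,
   \label{E:size} \\
   Y_n(a) \equiv n \pmod{a-1}, \label{E:index} \\
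   X_n(a)-(a-2)Y_n(a) \equiv 2^n \pmod{4a-5}. \label{E:power}
\end{gather}
The use of these congruences to define exponentiation goes back to
J.~Robinson \cite{Rob52}.
That unknowns of quasi-polynomial size suffice was shown by
Adleman and Manders \cite{AM76}.

Let $F$ be as in Theorem~\ref{T:growth}.
Fix an integer $a_0 \ge 3$ such that
\begin{equation}
\label{E:F}
   (2a)^{\log_2 a} \le F(a) < 2^{a-2} \qquad \text{for all } a \ge a_0 .
\end{equation}
Let $\Pi(a,x,X,Y)$ be the conjunction of the conditions
\[
   a \ge a_0, \quad x<a-1, \quad X^2-(a^2-1)Y^2=1, \quad
   Y \le F(a), \quad Y \equiv x \pmod{a-1}.
\]
It is single-fold by Lemma~\ref{L:closure}.

\begin{lemma}
\label{L:Pell}
If $\Pi(a,x,X,Y)$ holds, then $(X,Y)=(X_x(a),Y_x(a))$ and $2^x \le 2F(a)$.
Conversely, if $a \ge a_0$ and $2^x \le a$, then $\Pi(a,x,X_x(a),Y_x(a))$ holds.
\end{lemma}

\begin{proof}
Suppose that $\Pi$ holds, and write $(X,Y)=(X_n(a),Y_n(a))$.
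Then $2^{n-1} \le F(a)$: this follows from \eqref{E:size} if $n \ge 1$,
and is clear if $n=0$.
So $n<a-1$ by \eqref{E:F}.
By \eqref{E:index}, $n \equiv x \pmod{a-1}$, and hence $n=x$.

For the converse, we have $x \le \log_2 a<a-1$, and
$Y_x(a) \le (2a)^x \le F(a)$ by \eqref{E:size} and \eqref{E:F}.
The congruence is \eqref{E:index}.
\end{proof}

\begin{lemma}
\label{L:exponentiation}
The function $(w,x) \mapsto w^x$ on $\N^2$, with $0^0=1$, is single-fold.
\end{lemma}

\begin{proof}
We first treat $w=2$.
Given $x,y \in \N$, put $a=y+a_0$ and $b=a+2F(a)$.
We claim that $y=2^x$ if and only if there are $X,Y,X',Y' \in \N$ with
\[
   \Pi(a,x,X,Y), \qquad \Pi(b,x,X',Y'), \qquad
   X'-(b-2)Y' \equiv y \pmod{4b-5}.
\]
If $y=2^x$, then $2^x \le a \le b$, so such numbers exist by
Lemma~\ref{L:Pell} and \eqref{E:power}.
Suppose instead that the three conditions hold.
The first gives $2^x \le 2F(a) \le b$.
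The other two give $2^x \equiv y \pmod{4b-5}$.
Since $y \le b<4b-5$, we get $y=2^x$.
Lemma~\ref{L:Pell} also shows that $X,Y,X',Y'$ are unique,
so $x \mapsto 2^x$ is single-fold.

For general $w$, put $M=wx+w+1$.
Then $w^x \le 2^{wx}<2^M-w$ and $w^x \equiv 2^{Mx} \pmod{2^M-w}$.
Thus $y=w^x$ if and only if $y<2^M-w$ and $2^M-w$ divides $2^{Mx}-y$.
This is a single-fold condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:single-fold}]
Let $A \subseteq \N^n$ be listable.
We use Matiyasevich's theorem \cite{Mat74}
(see also \cite[Chapter~7]{Mat93}):
there are terms $t_1(a,y)$ and $t_2(a,y)$, built from variables and natural
numbers by addition, multiplication and exponentiation, such that
$t_1(a,y)=t_2(a,y)$ has exactly one solution $y \in \N^l$ if $a \in A$,
and none otherwise.
By Lemma~\ref{L:exponentiation}, each such term defines a single-fold function.
Hence $\{(a,y): t_1(a,y)=t_2(a,y)\}$ is single-fold.
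It projects bijectively onto $A$, so Lemma~\ref{L:closure}(b) applies.
\end{proof}

\section{Polynomial bijections}
\label{S:bijections}

Let $W_0,W_1,\ldots$ be a standard enumeration of the listable subsets of $\N$.
The set $\{(e,n): n \in W_e\}$ is listable.
By Theorem~\ref{T:single-fold}, there are $k \ge 1$ and
$U \in \Z[e,n,y_1,\ldots,y_k]$ such that $U(e,n,y)=0$ has exactly one solution
$y \in \N^k$ if $n \in W_e$, and none otherwise.
This will be the $k$ of Theorem~\ref{T:parametrization}.

Define polynomials $J_1,J_2,\ldots$ by $J_1(x)=x$ and
\[
   J_{j+1}(x,z)=(J_j(x)+z)^2+z .
\]
By induction, $J_j \colon \N^j \to \N$ is injective and $J_j(x) \ge \|x\|$.

Fix $g \colon \N^r \to \Q^s$ and $m \ge r+k$ as in
Theorem~\ref{T:parametrization}.
After permuting coordinates, we may assume that the first coordinate $g_1$
has degree $d \ge 1$.
Choose $c \in \N^r$ at which the degree~$d$ part of $g_1$ does not vanish.
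Choose a nonzero integer $\lambda$ such that $p:=\lambda g_1$ has integer
coefficients and the degree~$d$ part of $p$ takes a value $\alpha \ge 1$ at $c$.
The polynomial $p(u+\tau c)-\alpha\tau^d$ in $(u,\tau)$ has total degree at
most $d$ and has no $\tau^d$ term.
Hence there is a constant $K \ge 1$ such that
\begin{equation}
\label{E:error}
   |p(u+\tau c)-\alpha\tau^d| \le K(1+\|u\|)\,\tau^{d-1}
   \qquad \text{whenever } u \in \N^r \text{ and } \tau \ge 1+\|u\| .
\end{equation}
Fix integers $B>2K$ and $N \ge 2$.

Write points of $\N^m$ as $x=(u,y)$ with $u \in \N^r$ and $y \in \N^{m-r}$.
For $e \in \N$, define
\begin{align*}
   L(x) &= J_m(x)+B, \\
   D_e(x) &= U(e,J_r(u),y_1,\ldots,y_k)^2+y_{k+1}^2+\cdots+y_{m-r}^2, \\
   Z_e(x) &= D_e(x)^2L(x)^4+D_e(x)L(x), \\
   \varphi_e(x) &= u+Z_e(x)^N c, \\
   f_e(x) &= g(\varphi_e(x)).
\end{align*}
Then $\varphi_e$ has integer coefficients and maps $\N^m$ into $\N^r$.
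Let $G_e=\{x \in \N^m: D_e(x) \ne 0\}$, and let $V_e=f_e(G_e)$.
Note that $V_e \subseteq g(\N^r)$.

On $\N^m-G_e$ we have $Z_e=0$ and therefore $f_e(u,y)=g(u)$.
By the choice of $U$, the projection $(u,y) \mapsto u$ is a bijection
\begin{equation}
\label{E:special}
   \N^m-G_e \longrightarrow \{u \in \N^r: J_r(u) \in W_e\}.
\end{equation}
The next lemma describes $f_e$ on the rest of $\N^m$.

\begin{lemma}
\label{L:generic}
For every $e \in \N$, the maps $Z_e$ and $f_e$ are injective on $G_e$, and
\begin{equation}
\label{E:lower}
   p(\varphi_e(x)) \ge Z_e(x)^2/2 > \|x\| \qquad \text{for all } x \in G_e .
\end{equation}
There is an algorithm that decides, given $e \in \N$ and $w \in \Q^s$,
whether $w \in V_e$.
\end{lemma}

\begin{proof}
Let $x=(u,y) \in G_e$, and write $D$, $L$, $Z$ for $D_e(x)$, $L(x)$, $Z_e(x)$.
Put $\sigma=DL^2$.
Then $Z=\sigma^2+DL$ with $1 \le DL \le \sigma$.
It follows that $\sigma=\lfloor \sqrt{Z} \rfloor$ and $L=\sigma/(Z-\sigma^2)$.
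So $Z$ determines $L$, which determines $x$.

We have $L \ge 1+\|x\|$, and $Z \ge L^2>2KL$ since $L \ge B$.
Put $\ell=Nd$, so $\ell \ge 2$.
Applying \eqref{E:error} with $\tau=Z^N$ yields
\begin{equation}
\label{E:close}
   |p(\varphi_e(x))-\alpha Z^\ell| \le KL\,Z^{\ell-N} \le KL\,Z^{\ell-2}
   < \tfrac12 Z^{\ell-1}.
\end{equation}
Thus $p(\varphi_e(x)) \ge Z^\ell/2 \ge Z^2/2$.
Also $Z^2/2 \ge Z \ge L>\|x\|$, which proves \eqref{E:lower}.

Now let $x'$ be a second point of $G_e$, and let $Z'=Z_e(x')$.
Since $Z' \ne Z$, we may assume that $Z'>Z$. Then
\[
   \alpha Z'^{\,\ell}-\alpha Z^\ell \ge Z'^{\,\ell-1}(Z'-Z)
   \ge \tfrac12 Z'^{\,\ell-1}+\tfrac12 Z^{\ell-1}.
\]
By \eqref{E:close} for $x$ and $x'$, we obtain
$p(\varphi_e(x'))>p(\varphi_e(x))$.
Hence $f_e(x') \ne f_e(x)$.

Finally, if $x \in G_e$ and $f_e(x)=w$, then $\|x\|<\lambda w_1$
by \eqref{E:lower}.
So to decide whether $w \in V_e$, it suffices to evaluate $D_e$ and $f_e$
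at finitely many points.
\end{proof}

\begin{proposition}
\label{P:fixed point}
Let $T \subseteq \N^r$ be a listable set on which $g$ is injective.
Then there exists $e \in \N$ such that $f_e$ is injective on $\N^m$ and
\[
   f_e(\N^m)=V_e \cup g(T).
\]
Such an $e$ can be computed from an algorithm that lists $T$.
\end{proposition}

\begin{proof}
For $e \in \N$, let
\[
   A_e=\{J_r(u): u \in T \text{ and } g(u) \notin V_e\}.
\]
By the last part of Lemma~\ref{L:generic}, there is a procedure that lists
$A_e$ when given $e$ and an algorithm listing $T$.
Kleene's recursion theorem, in its form with parameters
\cite[\S II.3]{Soa87}, therefore provides an index $e$, computable from the
algorithm for $T$, such that $W_e=A_e$.

For this $e$, the target of \eqref{E:special} is
$\{u \in T: g(u) \notin V_e\}$.
Since $g$ is injective on $T$, the map $f_e$ sends $\N^m-G_e$ bijectively
onto $g(T)-V_e$.
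By Lemma~\ref{L:generic}, it sends $G_e$ bijectively onto $V_e$.
These two images are disjoint, and their union is $V_e \cup g(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:parametrization}]
Let $T$ be the set of $u \in \N^r$ such that $g(u') \ne g(u)$ for all
$u' \in \N^r$ with $J_r(u')<J_r(u)$.
Only finitely many $u'$ are involved for each $u$, so $T$ is decidable.
The map $g$ sends $T$ bijectively onto $g(\N^r)$.
Let $e$ be as in Proposition~\ref{P:fixed point}.
Since $V_e \subseteq g(\N^r)$, we may take $\varphi=\varphi_e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $m_0=2k+2$, and let $m \ge m_0$.

(a) Take $r=s=1$, $g(u)=u$, and $c=\lambda=1$, so that
\[
   f_e(x)=u+Z_e(x)^N .
\]
For each $N \ge 2$, Proposition~\ref{P:fixed point} with $T=\N$ gives an $e$
for which $f_e$ is a packing polynomial.
The polynomial $D_e$ is not zero, because for each $u$ it vanishes at no more
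than one $y$.
Thus $Z_e$ is a nonzero multiple of the nonconstant polynomial $L$.
So $\deg f_e=N\deg Z_e \ge N$.

(b) The image of $\N^m$ under a polynomial in $\Z[x_1,\ldots,x_m]$ is listable.
Conversely, suppose that $S$ is listable and contains all integers $\ge n_0$,
where $n_0 \in \N$.
Choose $i$ such that $W_i=\{J_2(a,b): a,b \in \N,\ a-b \in S\}$.
Define $g \colon \N^{k+2} \to \Z$ by
\[
   g(a,b,y)=a-b+(b+n_0)\,U(i,J_2(a,b),y)^2 .
\]
The values of $g$ at the zeros of $U(i,J_2(a,b),y)$ are exactly the elements
of $S$.
Its other values are at least $n_0$, so they lie in $S$ too.
Hence $g(\N^{k+2})=S$.
Now apply Theorem~\ref{T:parametrization} with $r=k+2$.

(c) Take $g$ as in (a), with $N=2$.
For $i \in \N$, let $T_i$ be the set of $n \in \N$ such that $W_i$ has
at least $n$ elements.
The sets $T_i$ are listable uniformly in $i$.
By Proposition~\ref{P:fixed point}, from $i$ we can compute an $e$ such that
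$f_e$ maps $\N^m$ bijectively onto $V_e \cup T_i \subseteq \N$.

If $W_i$ is infinite, then $T_i=\N$, so $f_e$ is a packing polynomial.
If $W_i$ is finite, then so is $T_i$.
By \eqref{E:lower} and the injectivity of $Z_e$ on $G_e$, the set $V_e$ has at
most $\sqrt{2n}$ elements in $[0,n]$ for each $n$.
So in this case $V_e \cup T_i \ne \N$.
Thus $f_e$ is a packing polynomial if and only if $W_i$ is infinite.
By Rice's theorem, no algorithm decides the latter condition.
\end{proof}

\end{document}
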